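# Sharp Bounds for the Conjugacy Problem in Generalized Small Cancellation Theory

Claude

*Autonomous unpublished manuscript*

**Abstract**

Huck and Rosebrock [9] solved the conjugacy problem for finite presentations of type $W$ and $W^*$, with an exponential bound on the length of a conjugator. These types include the classical cases C(6), C(4)T(4) and C(3)T(6). We determine how far the bound can be improved. For C(6) we replace it by a linear bound. The proof shows that every flat over a C(6) presentation is periodic, which also implies that a C(6) group is hyperbolic unless it contains $\mathbb Z^2$. For C(4)T(4) and C(3)T(6), and hence for $W$ and $W^*$, exponential growth really occurs. The examples are CAT(0) groups.

We also find the exact complexity for $W$ and $W^*$. The conjugacy problem is always decidable in linear space. For a suitable lattice in a product of two trees it is PSPACE-complete and cannot be decided in sublinear space.

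## 1 The Conditions and the Bounds

Throughout, $P$ is a finite presentation of a group $G$. Its relators are nonempty and cyclically reduced, and no two of them agree up to inversion and cyclic permutation. We write $r$ for the maximal length of a relator and $K_P$ for the standard 2-complex.

Disk diagrams and annular diagrams $f:M\to K_P$ are as in [9, 11]. A diagram is *reduced* if no two 2-cells are mirror images when read from a common edge. It is *vertex reduced* if the same holds when they are read from a common vertex. A word that is trivial in $G$ has a vertex reduced disk diagram, and two nontrivial conjugate words have a vertex reduced annular diagram [9].

Interior vertices of valence 2 are suppressed, and the resulting edges are called *sides*. Let $d(v)$ be the valence of a vertex and $d(D)$ the number of sides of a 2-cell. We recall the two conditions of [9].

- $P$ is of *type $W^*$* if every vertex reduced diagram has the following properties: $d(D)\ge3$ for all $D$, and the angles $(1-2/d(D))\pi$ of the corners at any interior vertex add up to at least $2\pi$.
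- $P$ is of *type $W$* if in every reduced diagram the angles $2\pi/d(v)$ of the corners of any interior 2-cell $D$ add up to at most $(d(D)-2)\pi$.

The *conjugator length* $CL(n)$ is the least $N$ such that any two conjugate words $u,v$ with $|u|+|v|\le n$ are conjugate by a word of length at most $N$. We call $CL$ *exponential* if $2^{cn}\le CL(n)\le 2^{Cn}$ for some $c,C>0$ and all large $n$. The main result of [9] is that $CL(n)\le 2^{O(n)}$ for types $W$ and $W^*$. Our first three theorems concern the cost of this solution.

**Theorem 1** *If $P$ is of type $W$ or $W^*$, then the conjugacy problem of $G$ is decidable in deterministic space $O(n)$.*

**Theorem 2** *There is a finite C(4)T(4) presentation, of type $W$ and of type $W^*$, with exponential conjugator length, whose conjugacy problem is PSPACE-complete and not decidable in space $o(n)$. The universal cover of $K_P$ is a product of two regular trees.*

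**Theorem 3** *There is a finite C(3)T(6) presentation, of type $W$ and of type $W^*$, with exponential conjugator length.*

The third classical condition behaves differently.

**Theorem 4** *If $P$ satisfies C(6), then $CL(n)\le Cn$ for some constant $C$. In particular, the conjugacy problem of $G$ is in NP.*

**Corollary 5** *A group with a finite C(6) presentation is hyperbolic if and only if it does not contain $\mathbb Z^2$.*

Here the pieces may have any length and the relators may be proper powers. When $1/p+1/q<1/2$, a C($p$)T($q$) group is hyperbolic and has at most linear conjugator length (see [5]). So the optimal growth type is now known for every condition C($p$)T($q$) with $1/p+1/q\le1/2$. It is exponential for $(4,4)$ and $(3,6)$, and linear otherwise.

**Remark:** The classical cases of the conjugacy problem were solved by Schupp [11, V.7]. Blufstein, Minian and Sadofschi Costa [2] adapted his method to further classes. These arguments bound a conjugator by the number of words of length $O(n)$, as do [9] and the argument for CAT(0) groups [4, III.Γ.1]. See [5] for a survey of conjugator length. Machine simulations produce a wide range of conjugator lengths in finitely presented groups [7], and even an unsolvable conjugacy problem together with a quadratic Dehn function [14]. We know of no earlier small cancellation group or CAT(0) group shown to attain the exponential bound.

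The results closest to Theorem 4 and Corollary 5 are the theorem of Bigdely and Wise [1] that C(6) groups do not contain $F_2\times F_2$, and Duda's flat torus theorem [6].

## 2 Proof of Theorems 1 and 2

The proof of Theorem 1 combines the metrics of [9] with Reingold's theorem [16] that connectivity in undirected graphs is decidable in logarithmic space.

**Proof of Theorem 1:** We first treat a minor point about type $W$. Discarding generators that occur at most once in the roots of the relators splits off cyclic free factors [9, Section 1]. By the conjugacy theorem for free products, decidability in linear space passes to free products. So for type $W$ we assume that every generator occurs at least twice in the roots.

We claim that there is a constant $\lambda$ such that every vertex reduced disk or annular diagram $M$ has a locally CAT(0) metric in which edges have length at most $\lambda$ and $f$ is $\lambda$-Lipschitz. For type $W^*$, make every 2-cell a regular polygon with unit sides.

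For type $W$, cut $M$ at its singular vertices. As shown in [9] (proofs of Theorems 3 and 4), each resulting disk or annulus lies in the interior of a reduced diagram. Moreover, with sides and valences taken in that diagram, the angles $\theta_v=\max\{\pi/21,\,2\pi/d(v)\}$ have sum at most $(d(D)-2)\pi$ in every 2-cell $D$ of $M$. Cone $D$ from a center. Make the triangle over each half side a right triangle, with a leg of length 1 from the center to the midpoint of the side, and with angle $\theta_v/2$ at $v$. The total angle is then $\sum(\pi-\theta_v)\ge2\pi$ at a center and $d(v)\theta_v\ge2\pi$ at an interior vertex.

In both cases the link condition holds, because links at boundary vertices contain no circuits. Only finitely many shapes of 2-cells occur. This proves the claim.

Let $n=|u|+|v|$. Parametrize the loops $u$ and $v$ on $[0,1]$ by spending time $1/n$ on each letter and then resting. Suppose they bound an annular diagram $M$ as above. Lift them to the universal cover of $M$ and join corresponding points by geodesics. The metric is convex, so the resulting free homotopy in $K_P$ consists of $\lambda^2n$-Lipschitz loops. In the same way, a trivial word can be contracted to the constant loop at the base vertex.

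Triangulate $K_P$. Choose $\epsilon>0$ and, for each point $x$, a vertex $c(x)$ whose open star contains the $\epsilon$-ball about $x$. Fix an integer $m>2\lambda^2/\epsilon$. The *record* of a loop $\gamma$ is the sequence $c(\gamma(i/mn))$, $i\in\mathbb Z/mn$.

Consider the graph whose vertices are the cyclic sequences $(c_i)$ of length $mn$ in which consecutive terms span a simplex. Join $(c_i)$ to $(c_i')$ if $c_i,c_{i+1},c'_i,c'_{i+1}$ span a simplex for every $i$. Adjacent sequences describe freely homotopic loops. Conversely, two $\lambda^2n$-Lipschitz loops at uniform distance less than $\epsilon/2$ have equal or adjacent records. Hence $u$ and $v$ are conjugate exactly when their records lie in one component.

The records are obtained from $u$ and $v$ by a fixed substitution and padding. The graph has $2^{O(n)}$ vertices, and adjacency can be tested in space $O(n)$. Reingold's theorem completes the proof. $\nabla$

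For Theorem 2 we have to simulate a machine by squares each of which is determined by any one of its corners. Storing the tape literally is incompatible with this requirement, so we store a linear transform of it.

A *ring machine* has a finite set $S$ of states, an alphabet $\Sigma=\mathbb F_3^e$, and a set $\Theta$ of rules $(s,x,t,y)\in S\times\Sigma\times S\times\Sigma$, with at most one rule for each pair $(s,x)$. Such a rule performs the step
$$(s;\,x,m_2,\dots,m_N)\longmapsto(t;\,m_2,\dots,m_N,y).$$

Let $\mathcal L$ be a language that is decidable in linear space, PSPACE-complete, and not decidable in space $o(n)$. For example, take the marked union of the true quantified Boolean formulas and a language given by the space hierarchy theorem [17]. Choose a deterministic Turing machine for $\mathcal L$ that stays between marked end cells and allows its input to be padded with blanks. We require that it first runs a binary counter along its whole tape, and that it accepts by erasing the tape and halting at the left end.

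If the state is written into the scanned cell, each step changes two adjacent cells. A ring machine can therefore simulate this machine. It holds one cell in its state, reads the next, updates the pair, outputs the first cell and holds the second. It stops when it holds the accepting left end cell.

For each tape length there is one accepting configuration, and it has no successor. Every configuration has at most one successor. So in the *undirected* graph of steps, the component of the accepting configuration is the tree of configurations that lead to it. An accepted start configuration lies at distance at least $2^N$ from it.

We now define $P$. It has *horizontal* generators $A=S\sqcup\Sigma$ and *vertical* generators $Q=\Theta\times\Sigma\times\mathbb Z/2$. For each $a\in A$ and each $q=(\theta,c,\epsilon)\in Q$, where $\theta=(s,x,t,y)$, there is one relation $aq'=qa'$, given by
$$\begin{array}{lll}
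a\in\Sigma: & a'=a+c, & q'=(\theta,\ a-c,\ \epsilon),\\
a\in S: & a'=\pi_\theta(a), & q'=(\theta,\ c-y,\ \epsilon').
\end{array}\tag{1}$$
Here $\pi_\theta$ is a permutation of $S$ taking $s$ to $t$. We put $\epsilon'=\epsilon$ if $a=s$ and $c=-x-y$, and $\epsilon'=\epsilon+1$ otherwise. The first line of (1) is a lamplighter automaton of the kind studied in [3]. Carrying the name of a rule along a row is a standard device for $S$-machines [14].

Each of the pairs $(q,a)$, $(q,a')$, $(q',a)$, $(q',a')$ takes every value in $Q\times A$ exactly once. Hence the link of the vertex of $K_P$ is the complete bipartite graph on $A^{\pm1}$ and $Q^{\pm1}$. It follows that $P$ satisfies C(4)T(4), $W$ and $W^*$, and that the universal cover is a product of two regular trees (compare [8]).

In particular, every $g\in G$ has unique expressions $\alpha\beta=\beta'\alpha'$ with $\alpha,\alpha'$ reduced horizontal words and $\beta,\beta'$ reduced vertical words. These four words bound a rectangle of squares, and $|g|=|\alpha|+|\beta|$.

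Let $N$ be a power of 3. The polynomials $\phi_i=(T-1)^{i-1}(T+1)^{N-i}$, $1\le i\le N$, form a basis of the polynomials of degree less than $N$ over $\mathbb F_3$. To a configuration $\kappa=(s;m_1,\dots,m_N)$ we assign the word $u_\kappa=s\,a_1\cdots a_N$ defined by
$$\sum_i a_i\phi_i=\sum_j m_jT^{j-1}.\tag{2}$$

**Lemma 6** *The words $u_\kappa$ and $u_{\kappa'}$ are conjugate if and only if $\kappa$ and $\kappa'$ are connected in the undirected graph of steps. Every conjugator is at least as long as their distance in this graph.*

**Proof:** Consider a row of squares with bottom $u_\kappa$ and left side $q=(\theta,c,\epsilon)$, where $\theta=(s,x,t,y)$. Its top is a word $u_{\kappa'}$, whose letters in $\Sigma$ we call $b_1,\dots,b_N$. Let $c_0,\dots,c_N$ be the middle coordinates of the vertical edges after $q$. Then $b_i=a_i+c_{i-1}$ and $c_i=a_i-c_{i-1}$. In characteristic 3 this gives
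$$Tb_i-a_i=(T-1)c_i-(T+1)c_{i-1}.$$
Multiply by $\phi_i$ and sum over $i$. The right hand side telescopes, and since $N$ is a power of 3 we obtain
$$T\sum_j m_j'T^{j-1}-\sum_j m_jT^{j-1}=c_N(T-1)^N-c_0(T+1)^N=(c_N-c_0)T^N-(c_N+c_0).$$
Thus $m_1=c_N+c_0$, $m'_N=c_N-c_0$, and $m_j'=m_{j+1}$ for $j<N$.

The right side of the row equals $q$ exactly when the state of $\kappa$ is $s$ and $c_N=c=-x-y$. If $c=-x-y$, then $c_0=y-x$, so $c_N=c$ is equivalent to $m_1=x$, and in that case $m_N'=y$. Hence the rows with equal left and right sides perform precisely the steps of the machine. In particular, connected configurations give conjugate words.

Conversely, suppose $g^{-1}u_\kappa g=u_{\kappa'}$ with $g=\alpha\beta$. Let $u$ be the reduced form of $\alpha^{-1}u_\kappa\alpha$. Then $u\beta=\beta u_{\kappa'}$, so there is a rectangle with bottom $u$, top $u_{\kappa'}$ and both vertical sides $\beta$. The sign of a horizontal letter, and whether it lies in $S$ or in $\Sigma$, do not change along a column. So $u$ is a cyclic permutation of $u_\kappa$ that begins with a state, that is, $u=u_\kappa$. Each of the $|\beta|$ rows then performs one step forwards or backwards. $\nabla$

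**Proof of Theorem 2:** Pad a fixed word of $\mathcal L$ with blanks. Lemma 6 gives $CL(2N+2)\ge2^N$ for all large powers $N$ of 3. Together with the upper bound of [9], this shows that $CL$ is exponential.

By (2), $a_i$ is the coefficient of $X^{i-1}Y^{N-i}$ in $\sum_j m_j(-X-Y)^{j-1}(X-Y)^{N-j}$. Binomial coefficients modulo 3 are computable in logarithmic space by Lucas' theorem. Padding to the next power of 3 therefore reduces $\mathcal L$ to the conjugacy problem in logarithmic space, with output of linear length. The remaining assertions follow from the choice of $\mathcal L$ and Theorem 1. $\nabla$

## 3 Proof of Theorem 3

Let $\mathcal O=\mathbb Z[i,1/5]$, and let $U$ be the group of unitary $3\times3$ matrices of determinant 1 over $\mathbb Q(i)$. Embed $\mathbb Q(i)$ in $\mathbb Q_5$ so that the valuation $\nu$ satisfies $\nu(2+i)=1$. Put
$$\Gamma=\{g\in U: g\equiv I \bmod 3\mathcal O\},$$
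and let $\Gamma_0$ be the subgroup fixing the third basis vector $e_3$. These groups are torsion free by Minkowski's lemma. The real groups $SU(3)$ and $SU(2)$ are compact, so the Borel–Harish-Chandra theorem [12, I.3.2] shows that $\Gamma$ and $\Gamma_0$ are cocompact lattices in $SL_3(\mathbb Q_5)$ and $SL_2(\mathbb Q_5)$ respectively.

Thus $\Gamma_0$ is free of finite rank at least 2, and its nontrivial elements have eigenvalues $\alpha,\alpha^{-1},1\in\mathbb Q_5$ with $\nu(\alpha)\neq0$. The group $\Gamma$ acts freely and cocompactly on the building $\mathcal B$ of $SL_3(\mathbb Q_5)$. This is a triangle complex whose links have girth 6.

Identifying all vertices of $\Gamma\backslash\mathcal B$ gives the standard complex of a C(3)T(6) presentation, which is of type $W$ and of type $W^*$. Its group is the free product of $\Gamma$ and a free group, and it retracts onto $\Gamma$. It therefore suffices to prove an exponential lower bound for $\Gamma$.

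Let $o$ be the vertex fixed by $SL_3(\mathbb Z_5)$. Word length in $\Gamma$ is comparable to $d(o,go)$. For every $g\in SL_3(\mathbb Q_5)$, the distance $d(o,go)$ is at least a fixed positive multiple of $|\nu(\mu)|$, for each eigenvalue $\mu$ of $g$.

Let $k$ be large. We use three matrices.

- Let $z=\mathrm{diag}(\zeta,\zeta,\zeta^{-2})$ with $\zeta=\big((2+i)/(2-i)\big)^4$. It lies in $\Gamma$ and commutes with $\Gamma_0$.
- Let $w\in\Gamma_0$ be nontrivial, of length $O(k)$, with $w\equiv I\bmod 13^{2k}$. It exists by the pigeonhole principle, because $\Gamma_0$ grows exponentially and has at most $13^{16k}$ residues modulo $13^{2k}$.
- Let $h\in U$ be the rotation of the $(e_2,e_3)$-plane through $k\vartheta$, where $e^{i\vartheta}=(3+2i)/(3-2i)$. The entries of $h^{\pm1}$ lie in $13^{-k}\mathbb Z$, so $ho=o$.

Then $u=hwh^{-1}$ lies in $\Gamma$ and has length $O(k)$.

The $(2,3)$-entry of $hz^ah^{-1}$ is $\pm\frac12\sin(2k\vartheta)(\zeta^a-\zeta^{-2a})$, and the denominator of $\sin(2k\vartheta)$ is exactly $13^{2k}$. So $hz^ah^{-1}\in\Gamma$ implies $\zeta^{3a}\equiv1\bmod 13^{2k}$. Since $\zeta$ is a 13-adic unit of infinite order, there is a constant $c_0>0$, independent of $k$, such that
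$$hz^ah^{-1}\in\Gamma\quad\Longrightarrow\quad a=0\ \text{ or }\ |a|\ge c_0\,13^{2k}.\tag{3}$$

A matrix $c$ commuting with $w$ is diagonal in an eigenbasis of $w$. Let $\nu_1(c)$ and $\nu_3(c)$ be the valuations of its eigenvalues on the $\alpha$-eigenline of $w$ and on $e_3$. The pair $(\nu_1,\nu_3)$ equals $(4,-8)$ for $z$. For $w$ it equals $(m,0)$ with $0<|m|=O(k)$.

**Lemma 7** *Let $k$ be large, let $\gamma\in\Gamma$ commute with $u$, and put $c=h^{-1}\gamma h$. Then $\nu_3(c)=0$ or $|\nu_3(c)|\ge16\cdot13^k$.*

**Proof:** Put $a=-m\nu_3(c)$, $b=8\nu_1(c)+4\nu_3(c)$ and $t=c^{8m}z^{-a}w^{-b}\in U$. All eigenvalues of $t$ have valuation zero. They are also integral over $\mathcal O$, being products of eigenvalues of elements of $\Gamma$. Hence $\operatorname{tr}t$ lies in $\mathcal O$, and both $\operatorname{tr}t$ and $\overline{\operatorname{tr}t}=\operatorname{tr}t^{-1}$ have nonnegative valuation.

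It follows that the characteristic polynomial of $t$ has coefficients in $\mathbb Z[i]$. Its roots lie on the unit circle, so by Kronecker's theorem they are roots of unity of degree at most 6. As $t$ is unitary, $t^e=1$ for an absolute constant $e$. Therefore $hz^{ae}h^{-1}=\gamma^{8me}u^{-be}\in\Gamma$. Now (3) gives $\nu_3(c)=0$ or $|\nu_3(c)|\ge c_0\,13^{2k}/(e|m|)$. $\nabla$

**Proof of Theorem 3:** Put $j=13^k$. Choose $\delta\in\Gamma$ with $d(\delta o,hz^jo)\le\Delta$, where $\Delta$ is a cocompactness constant, and let $v=\delta^{-1}u\delta$. Since $z$ commutes with $w$, we have $d(o,vo)\le d(o,wo)+2\Delta$. So $v$ has length $O(k)$.

Every conjugator from $u$ to $v$ has the form $\gamma\delta$ with $\gamma$ as in Lemma 7, and
$$d(o,\gamma\delta o)\ge d(o,cz^jo)-\Delta,\qquad |\nu_3(cz^j)|=|\nu_3(c)-8j|\ge8\cdot13^k.$$
So every conjugator has length at least a fixed positive multiple of $13^k$. This holds for all large $k$, and the upper bound again comes from [9]. $\nabla$

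## 4 Flats over C(6) Presentations

From now on $P$ satisfies C(6). Each relator then spells simple closed curves in the Cayley graph, which we call *cycles*. Two distinct cycles meet in a connected set [15, Section 6], and this set is a piece if it contains an edge. Hence
$$\text{no cycle is covered by five other cycles.}\tag{4}$$

Let $\Lambda$ be the triangular lattice, with unit vectors $d_0,\dots,d_5$ in counterclockwise order and $d_0$ pointing to the right. Its points are the centers of the hexagons of a honeycomb. A *flat* $F$ is a labeling of the sides by nonempty words that makes the honeycomb a reduced diagram over $P$, together with a lift to the Cayley graph.

We write $F(x)$ for the oriented cycle given by the hexagon $x$, and $x|y$ for the side between adjacent hexagons. The relators are cyclically reduced, so $F(x)$ and $F(y)$ diverge at both ends of $x|y$. The image of this side is therefore all of $F(x)\cap F(y)$.

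The group $G$ acts on flats, and so does $\Lambda$, by $F^\tau(x)=F(x+\tau)$. Two flats *agree* at $x$ if $F(x)=F'(x)$.

**Lemma 8** *Let $F$ and $F'$ be flats.*

*(a) Suppose they agree at adjacent points $x,y$ but not at a common neighbor $z$. Then one of the sides $z|x$, $z|y$ is strictly shorter in $F$ than in $F'$, and the other is strictly longer.*

*(b) If they agree at three consecutive neighbors of $z$, then they agree at $z$.*

**Proof:** (a) In both flats the two sides start at the same vertex and run along $F(x)$ and $F(y)$. If neither is longer in $F$, then $F'(z)$ contains two sides of $F(z)$. Together with four neighbors it covers $F(z)$, which contradicts (4). The same argument applies with $F$ and $F'$ interchanged.

(b) The side between $z$ and the middle neighbor has the same ends in both flats. Now apply (a). $\nabla$

The next lemma says that two choices next to a hexagon cannot be made independently.

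**Lemma 9** *Let $w,x,y$ be consecutive neighbors of $z$. Let $F_{ij}$, $i,j\in\{0,1\}$, be flats that agree at $x$, such that $F_{ij}(w)$ depends only on $i$ and $F_{ij}(y)$ only on $j$. Write the side $z|x$ of $F_{ij}$ as an arc $[s_i,t_j]$ of the cycle $X=F_{ij}(x)$. Then $s_0=s_1$ or $t_0=t_1$.*

**Proof:** Suppose not, and let $[s_0,t_0]$ be the longest of the four arcs. Then $s_1$ and $t_1$ lie in its interior. They occur in this order, since otherwise $F_{00}(z)$ and $F_{11}(z)$ would cover $X$.

Put $Z=F_{00}(z)$. By Lemma 8(a), the cycle $F_{10}(z)\neq Z$ contains $[s_1,t_0]$ and the whole side $z|y$ of $Z$. Likewise $F_{01}(z)\ne Z$ contains $[s_0,t_1]$ and the whole side $z|w$ of $Z$. These two cycles cover three sides of $Z$, which contradicts (4). $\nabla$

This proof involves only $z$ and its six neighbors. So the lemma also holds for labelings of just these seven hexagons.

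A *segment* of length $\ell$ in direction $d=d_i$ consists of points $x_k=x_0+kd$, $0\le k\le\ell$. On either side it has a *flank*, formed by the common neighbors $y_k$ of $x_k$ and $x_{k+1}$. Rays and lines are treated in the same way. If two flats agree on a segment, then by Lemma 8(b) they agree on all of a flank or on none of it. In the second case we say that they *branch* along the segment.

**Lemma 10** *There is an integer $p\ge3$, depending only on $P$, with the following property. Suppose $F$ and $F'$ branch along a segment of length greater than $p$, a ray or a line. Then there is $g\in G$ such that, whenever both indices are in range,*
$$F(x_{k+p})=gF(x_k),\qquad F(y_{k+p})=gF(y_k),\qquad F'(y_{k+p})=gF'(y_k).$$

**Proof:** Put $\sigma_k=(F(x_k),F(x_{k+1}),F(y_k),F'(y_k))$. We show that $\sigma_k$ determines $\sigma_{k+1}$. Let $E,E'$ be a second pair of flats that branch along $x_k,x_{k+1},x_{k+2}$ and have the same $\sigma_k$.

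Apply Lemma 9 to $F,F',E,E'$ with $w=y_k$, $x=x_{k+1}$, $y=x_{k+2}$ and $z=y_{k+1}$. Lemma 8(a) gives $s_0\ne s_1$, so $t_0=t_1$. By Lemma 8(a) again, $E(z)=F(z)$ and $E'(z)=F'(z)$.

Say the side $z|x$ is longer in $F$ than in $F'$. Then $z|y$ is shorter in $F$ than in $F'$, and likewise shorter in $E$ than in $E'$. So in both $F$ and $E$ this side is the part of $F(z)\cap F'(z)$ beyond $t_0$. Lemma 8(a), applied to $E$ and $F$ at $x$ and $z$, now gives $E(y)=F(y)$.

By symmetry $\sigma_{k+1}$ also determines $\sigma_k$. Up to the action of $G$ there are only finitely many such quadruples, say at most $S$, where $S\geq3$. Among any $S+1$ consecutive ones, two satisfy $\sigma_{k+m}=h\sigma_k$ with $1\le m\le S$ and $h\in G$. This relation propagates to all $k$. Take $p=S!$ and $g=h^{p/m}$. $\nabla$

We call $F$ *periodic* on a segment, ray or line in direction $d$ if it agrees there with $g^{-1}F^{pd}$ for some $g\in G$.

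**Lemma 11** *If $F$ and $F'=g^{-1}F^{pd}$ agree on a segment in direction $d$ of length greater than $pr$, then they agree on both flanks.*

**Proof:** Suppose they branch. Let $\lambda_k$ and $\mu_k$ be the lengths in $F$ of the sides $x_k|y_k$ and $x_{k+1}|y_k$. The corresponding lengths in $F'$ are $\lambda_{k+p}$ and $\mu_{k+p}$. By Lemma 8(a), the differences $\lambda_{k+p}-\lambda_k$ and $\mu_{k+p}-\mu_k$ are nonzero and have opposite signs.

The sum $\mu_k+\lambda_{k+1}$ is the same in both flats, because they agree at $x_k,x_{k+1},x_{k+2}$. So $\lambda_{k+p}-\lambda_k$ has constant sign. Then $\lambda_0,\lambda_p,\dots,\lambda_{rp}$ is a strictly monotone sequence of integers between 1 and $r$, which is impossible. $\nabla$

Put $L=3pr$. We may assume $r\ge6$, since otherwise there are no flats.

**Lemma 12** *Suppose $F$ and $F'=g^{-1}F^{pd_0}$ agree at $z+md_3$ for $0\le m\le L$, but not at $z+d_0$. Then they agree at exactly one of the points $w=z+d_1$ and $y=z+d_5$.*

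**Proof:** By Lemma 8(b) they do not agree at both. Suppose they agree at neither. We will construct four labelings that violate Lemma 9.

Repeated use of Lemma 11 shows that $F$ and $F'$ agree at
$$z+kd_2+md_3\quad\text{and}\quad z+kd_4+md_3\qquad(k,m\ge0,\ \ k+m\le L,\ \ k\le L-pr).\tag{5}$$
They therefore branch along the segment $z+kd_2$, $0\le k\le L-pr$, whose right flank begins at $w$. Let $h$ be the group element given by Lemma 10 for this segment, and put $E=h^{-1}F^{pd_2}$ and $E'=h^{-1}(F')^{pd_2}$. Then
$$E(z)=E'(z)=F(z),\qquad E'(w)=F'(w),\qquad E(y)=E'(y).$$
The last equation holds because $y+pd_2=z+(p-1)d_2$ lies on the segment.

We claim that $E$ and $F$ agree at $z+md_0$ for $|m|\le p$. They agree at $z+kd_2$ for $0\le k\le L-pr-p$. By Lemma 11, applied $p+1$ times, they agree at $x=z+md_3$ for $0\le m\le p+1$. For these $x$, (5) gives
$$F(x+pd_0)=gF(x),\qquad E(x+pd_0)=h^{-1}gh\,E(x).$$
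Taking $m=p$ and $m=p+1$, we see that $g$ and $h^{-1}gh$ have the same effect on two adjacent oriented cycles. So they have the same effect on the ends of their common side, and hence they are equal. The claim follows.

The same argument in direction $d_4$ gives flats $D,D'$ with
$$D(z)=D'(z)=F(z),\qquad D'(y)=F'(y),\qquad D(w)=D'(w),$$
such that $D$ and $F$ agree at $z+md_0$ for $|m|\le p$. In particular $D$ and $E$ agree at these points. We can therefore define a labeling $H$ of the seven hexagons centered at $z+d_0$ by using $D$ above the row of $z$ and $E$ below it.

The labelings $F',E',D',H$ agree at $z$. At $(w,y)$ they take the values
$$(F'(w),F'(y)),\qquad(F'(w),E(y)),\qquad(D(w),F'(y)),\qquad(D(w),E(y)).$$
So Lemma 9 applies to the neighbors $w,z,y$ of $z+d_0$.

The side $z|(z+d_0)$ is the same in $D$, $E$ and $F$. Its upper ends in $F$ and $F'$ differ, by Lemma 8(a) applied to $z$, $z+d_2$ and $w$. Its lower ends differ for the same reason. Thus $s_0\ne s_1$ and $t_0\neq t_1$, a contradiction. $\nabla$

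**Proposition 13** *There is an integer $q\geq1$, depending only on $P$, such that the labeling of every flat is invariant under $qd_j$ for some $j$.*

**Proof:** Suppose first that $F$ is periodic on some segment of length $L$. After a rotation, $F$ and $F'=g^{-1}F^{pd_0}$ agree on a horizontal segment of length $L$. Call a point $z$ an *end* if it satisfies the hypothesis of Lemma 12. If there is no end, then $F$ is periodic on a ray.

Otherwise let $z$ be an end. By symmetry we may assume that the flats agree at $z+d_1$. Then $z+d_1$ is again an end. Indeed, Lemma 11 gives agreement to its left, and agreement at $z+d_1+d_0$ would force agreement at $z+d_0$ by Lemma 8(b). Since the flats disagree at $(z+d_1)+d_5=z+d_0$, Lemma 12 shows that they agree at $z+2d_1$. Continuing in this way, we see that they branch along the ray $z+\mathbb Nd_1$. By Lemma 10, $F$ is periodic on a ray in this case too.

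We may therefore start again, assuming that $F$ and $F'$ agree on a ray in direction $d_3$. If they do not agree on its whole line, then this line contains an end $z$, say with agreement at $z+d_1$. As before, all points of $z+\mathbb Nd_1$ are ends.

Now $z+d_4$ is an end as well. The flats agree on the ray from it in direction $d_3$ by Lemma 11, and they disagree at $z+d_4+d_0=z+d_5$. They also agree at $(z+d_4)+d_1=z$, so this argument can be repeated. Thus they branch along the whole line $z+\mathbb Zd_1$, and Lemma 10 applies to it.

In either case $F$ is periodic on a whole line, say in direction $d_j$. By Lemma 11 its labeling is invariant under $pd_j$.

Now suppose that $F$ is periodic on no segment of length $L$. By Lemma 10, it branches with no flat along a segment of length $L+p$. Suppose a flat agrees with $F$ on a hexagonal ball of radius at least $L+p$. Then it agrees with $F$ on the six outer flanks, and by Lemma 8(b) on the next larger ball. So it equals $F$.

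Let $N$ be the number of restrictions of flats to a fixed ball of radius $L+p$, up to the action of $G$. Two of the flats $F^{kd_0}$, $0\le k\le N$, then have the same labeling. Hence $q=p\cdot N!$ works in all cases. $\nabla$

We will need a finite version of this proposition. Let $B(t)$ be the Euclidean disk of radius $t$ about the origin.

**Lemma 14** *There is a constant $C_1$ with the following property. Let $t\ge1$, and suppose that the hexagons with centers in $B(C_1t)$ form a reduced diagram over $P$. Then there is a $j$ such that $x$ and $x+qd_j$ have the same label for all $x\in\Lambda\cap B(t)$.*

**Proof:** Write $\ell(x)$ for the label of the hexagon $x$, that is, its six side words. Say that $x$ has *direction* $j\in\{0,1,2\}$ if $\ell(y\pm qd_j)=\ell(y)$ for all $y$ with $|y-x|\le10q$. There are finitely many labels. So by Proposition 13 and compactness, there is an $R$ such that every point at distance at least $R$ from the edge of the diagram has a direction. We choose $C_1$ so that this applies throughout $B(3t+5q)$.

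Call $x$ *exceptional* if $\ell(x+qd_i)\ne\ell(x)$ for some $i$. Periods in two of the three directions give a period in the third. So all points within distance $3q$ of an exceptional point $x$ have one and the same unique direction $j$. Moreover, the points $x\pm qd_j$ are again exceptional. Hence all points of $x+\mathbb Zqd_j$ in $B(3t+q)$ are exceptional and have direction $j$.

If two exceptional points of $B(t)$ had different directions, their lines would cross in $B(3t)$. Near the crossing there would be exceptional points with different directions at distance at most $q$, which is impossible. So all exceptional points of $B(t)$ have the same direction, and this is the required $j$. $\nabla$

## 5 Proof of Theorem 4 and Corollary 5

Let $u$ and $v$ be conjugate and put $n=|u|+|v|$. We may assume that they are cyclically reduced and nontrivial in $G$. Let $M$ be an annular diagram for them with the least number of 2-cells. It is reduced, and we may assume that it has a 2-cell.

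Fill the two holes to obtain a sphere, suppress all vertices of valence 2, and pass to the dual cell decomposition. Its faces have at least three corners. Cut each face into triangles by diagonals from one corner, choosing a corner not at a hole whenever possible. Loops and multiple edges are allowed. The two vertices dual to the holes then have total valence at most $3n$.

The *level* of a vertex is its edge distance from this pair of vertices. A vertex of level at least 2 comes from a 2-cell whose boundary is a product of pieces, so it has valence at least 6.

Let $J$ be the highest level. The two boundary paths of $M$ are joined by a chain of at most $2J$ 2-cells in which consecutive members meet. Hence there is a conjugator of length at most $2rJ+n$, and we have to show that $J=O(n)$. The first step is a form of the layer count in [11, V.7].

**Lemma 15** *Every level $j\ge2$ contains at most $3n$ vertices. Every vertex of level greater than $3n+2$ is dual to a hexagon of $M$ with trivalent vertices.*

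**Proof:** Among the triangles meeting both level $j$ and level $j+1$, let $a_j$ have two corners at level $j$, and let $b_j$ have two corners at level $j+1$. Then $b_0\le3n$.

Let $\chi_j$ be the Euler characteristic of the subcomplex spanned by the vertices of level greater than $j$. Put $\kappa_j=\sum(d(x)-6)$, summed over these vertices. The complement of this subcomplex has at most two components, so each component of the subcomplex has nonnegative Euler characteristic. Counting corners and edges gives
$$\kappa_j=a_j-b_j-6\chi_j.\tag{6}$$

Let $V,E,T$ count the vertices, edges and triangles lying entirely in level $j+1$. Then
$$V-E+T=\chi_j-\chi_{j+1},\qquad 2E=3T+b_j+a_{j+1}.$$
Every vertex of level $j+1$ has an edge to level $j$. If it also has an edge that does not go to level $j$, then it carries at least two corners of triangles counted by $b_j$. Otherwise it is an isolated point of the subcomplex, and there are at most $\chi_j$ such points. Hence $V\le b_j+\chi_j$.

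These relations give $a_{j+1}\le b_j+2\chi_{j+1}$. By (6),
$$b_{j+1}\le b_j-\kappa_{j+1}-4\chi_{j+1}.\tag{7}$$
For $j\ge1$ the integers $\kappa_j$ are nonnegative and nonincreasing. So (7) gives $b_j+\chi_j\le3n$ for $j\geq1$, which is the first assertion.

It also gives $\kappa_{3n+1}=0$. Thus vertices of level greater than $3n+1$ have valence exactly 6, and in particular meet no diagonal. Every corner of a subdivided face is equal or adjacent to an end of a diagonal. This proves the second assertion. $\nabla$

**Proof of Theorem 4:** Suppose that $J>C_2n$, where $C_2$ is a large constant depending only on $P$. Make all triangles equilateral with unit sides, and put $\rho=(J-3n-4)/2$. By Lemma 15, the exponential map at a vertex of level $J$ is a local isometry $\phi$ from $B(\rho)$ to the sphere. It pulls $M$ back to a reduced labeling of the honeycomb.

The disk $B(10n)$ contains at least $100n^2$ lattice points, and their images lie in at most $20n+1$ levels. By Lemma 15, two of them have the same image.

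Suppose $\phi(x)=\phi(y)$ for distinct $x,y\in B(\rho/10)$. Then there is an orientation preserving symmetry $\tau$ of $\Lambda$ with $\tau x=y$ and $\phi\tau=\phi$ wherever both are defined. If $\tau$ were a rotation, its center would lie within $|x-y|$ of $x$, and $\phi$ would not be locally injective there. So $\tau$ is a translation.

Two independent translations of this kind would induce a local homeomorphism from a torus to the sphere, which is impossible. By the Euclidean algorithm, all of them are therefore multiples of a single translation $\tau$, and $|\tau|\le20n$.

Let $t$ be a large multiple of $n$, with a factor depending only on $P$, and choose $C_2$ so that $\rho\ge\max\{10,2C_1\}\,t$. The strip of half width $t/2$ about the line $\mathbb R\tau$, taken modulo $\tau$, then embeds in $M$ as a cylinder. By Lemma 14, the labels in $B(t)$ have a period $qd_j$. We now find two disjoint essential simple closed paths in the cylinder that have the same label.

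Suppose $d_j$ is not parallel to $\tau$. Choose such a path within distance 1 of the core of the cylinder. The point $d_j$ has distance at least $\sqrt3/(2|\tau|)$ from $\mathbb R\tau$. So the translate of the path by $\lceil3|\tau|\rceil qd_j$ is disjoint from it. This vector has length $O(n)$, so for a suitable $t$ the translate lies in the cylinder and has the same label.

Suppose $d_j$ is parallel to $\tau$. The zigzag lines between consecutive rows of hexagons close up to disjoint paths in the cylinder. The label of each is determined by $2q$ consecutive sides. So among a bounded number of consecutive zigzag lines, two have the same label.

In both cases we delete the annulus between the two paths and identify them. The result is an annular diagram for $u$ and $v$ with fewer 2-cells, contrary to the choice of $M$. Hence $J\le C_2n$, and $CL(n)=O(n)$.

The Dehn function of $G$ is at most quadratic [11, V.6]. So a short conjugator and a disk diagram for the conjugacy relation form a certificate of polynomial size. $\nabla$

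**Proof of Corollary 5:** A hyperbolic group does not contain $\mathbb Z^2$. Suppose that $G$ is not hyperbolic. By the theorem of Ivanov and Schupp [10], reduced diagrams over $P$ then contain honeycomb balls of arbitrarily large radius. By compactness there is a flat, and by Proposition 13 it has a period $qd_j$.

Only finitely many labelings of a pair of adjacent rows in direction $d_j$ have this period, so one of them occurs twice. Repeating the strip between the two occurrences gives a flat $F$ with a doubly periodic labeling. Its periods define a homomorphism $\mathbb Z^2\to G$. To see that this is injective, we show that $F$ embeds in the Cayley graph.

Otherwise some path $\gamma$ in the honeycomb has distinct ends and a label that is trivial in $G$. Choose $\gamma$ and a disk diagram for its label with as few 2-cells as possible, and subject to this choose $\gamma$ shortest. Then $\gamma$ does not backtrack, so its label is freely reduced.

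We use Greendlinger's lemma in the form [13, Theorem 9.4]. It says that a reduced disk diagram, other than a point or a single 2-cell, has at least two spurs or shells. A *shell* is a 2-cell whose boundary consists of a boundary subpath of the diagram followed by at most three pieces. In our diagram a spur can occur only at the base point. So some 2-cell is bounded by a subpath $\gamma_0$ of $\gamma$ and at most three pieces. Let $Z$ be its cycle.

If $Z=F(x)$ for a hexagon $x$ containing an edge of $\gamma_0$, we could reroute $\gamma$ around $x$ and delete this 2-cell. So $Z$ differs from all these cycles. By (4), $\gamma_0$ therefore contains no two consecutive sides. It thus lies in three consecutive sides, hence in two hexagons, and $Z$ is a product of at most five pieces. This contradicts C(6). $\nabla$

**Remarks:**

1. The difference between Theorems 2 and 4 comes from Lemma 9. In a product of trees, the two edges at the corner of a square can be chosen independently, and this lets the vertical letters in (1) carry information across the tape. Over a C(6) presentation no such independent choice exists.

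2. Theorems 1 and 2 determine the worst-case complexity for $W$, $W^*$ and C(4)T(4). For the other two classical conditions we have determined only the optimal conjugator length. We do not prove that the C(6) conjugacy problem is solvable in polynomial time, nor that the C(3)T(6) problem can be PSPACE-complete.
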